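\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{mainthm}[thm]{Main Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Qb}{\overline{\mathbb{Q}}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\mo}{\mathcal{O}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\md}{\operatorname{mod}\text{-}}
\DeclareMathOperator{\Coh}{Coh}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\ns}{NS}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\ch}{ch}

\begin{document}
\title{Every birational map is a Bridgeland wall-crossing on a surface}
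\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

Let $S$ be a smooth projective surface. For $S=\PP^2$, Ohkawa \cite{Oh} identified moduli spaces of Bridgeland semistable objects with moduli spaces of modules over a finite dimensional algebra. By varying the stability condition he obtained birational transformations of Hilbert schemes of points.

We ask which birational transformations arise in this way when $S$ is arbitrary, and we show that all of them do (Main Theorem~\ref{main}). In particular, every finite run of the minimal model program, in any dimension, is a sequence of wall-crossings for one class on one surface (\S~\ref{mmp}). The varieties appear as connected components of the moduli spaces. A single surface suffices for all varieties defined over $\Qb$.

\subsection{Wall-crossing and birational geometry}

For $\beta\in\ns(S)\otimes\R$ and an ample divisor $\omega$, let $\sigma_{(\beta,\omega)}$ be the geometric stability condition of \cite{Br}, \cite{AB}. For $\alpha\in K(S)$, let $M_S(\alpha,\sigma)$ be the moduli space of $\sigma$-semistable objects with Chern character $\ch(\alpha)$. For all pairs $(\alpha,\sigma)$ used here it is a projective scheme (\S~\ref{geom}).

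Wall-crossing is known to run the minimal model program for moduli spaces of sheaves on $\PP^2$ \cite{ABCH}, \cite{LZ} and on K3 surfaces \cite{BM2}, among other cases. Toda asked whether the minimal model program of an arbitrary smooth projective variety $Y$ is a wall-crossing in $D^b(Y)$, and proved this when $Y$ is a surface \cite{To1}, \cite{To2}. We allow the category to change, and we then need no assumption on the dimension, the canonical class or the singularities of $Y$ beyond normality.

Our result can also be read as a global form of Murphy's law \cite{V}. It prescribes whole components of the moduli spaces and the maps between them.

\subsection{Moduli of modules as moduli of sheaves}

Let $B$ be the path algebra of a finite quiver without oriented cycles, modulo relations involving only paths of positive length. We call such an algebra \emph{triangular}. An exact, fully faithful, $\C$-linear functor whose image is closed under extensions is called a \emph{thick embedding}. Let $M^s_B(d,\theta)$ be King's moduli space of $\theta$-stable modules of dimension vector $d$ \cite{K}.

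The first step goes in the direction opposite to \cite{Oh}.

\begin{thm}\label{surf}
For every triangular algebra $B$ there are a smooth projective surface $S$, an ample divisor $\omega$ and a thick embedding $\Psi\colon\md B\to\Coh(S)$, with values in vector bundles, with the following property. Let $d\neq0$ be a dimension vector and $\alpha$ its image in $K(S)$. Then there is an affine map $\theta\mapsto\beta(\theta)$, defined on the weights with $\theta(d)=0$, such that $\sigma=\sigma_{(\beta(\theta),\omega)}$ satisfies the following.

\noindent\emph{(i)} A module $N$ of dimension vector $d$ is $\theta$-(semi)stable if and only if $\Psi(N)$ is $\sigma$-(semi)stable.

\noindent\emph{(ii)} $\Psi$ induces an open immersion $M^s_B(d,\theta)\to M_S(\alpha,\sigma)$.

\noindent\emph{(iii)} For a family $\N=(\N_i)$ of $\theta$-semistable modules over a projective base, the Bayer--Macr\`i class $\ell_\sigma$ of $\Psi(\N)$ is a positive multiple of $\sum_i\theta_ic_1(\N_i)$.
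\end{thm}

We prove Theorem~\ref{surf} in \S~\ref{sheaves}. It starts from Orlov's realization of simple modules as line bundles on a variety of large dimension \cite{Or}.

\subsection{Variation of torus quotients}\label{introgit}

Let $R=\bigoplus_{u\in\Z^k}R_u$ be a graded integral domain. We call $R$ \emph{positive} if it is generated over $\C$ by finitely many homogeneous elements whose degrees span $\R^k$ and lie in an open half-space.

Put $X=\Spec R$. Each $\chi\in\R^k$ defines a semistable locus $X_\chi\subset X$ for the action of $(\C^*)^k$, with a projective quotient $Y_\chi$. These are constant on finitely many chambers. If $\chi$ lies in a chamber, every $\chi'\in\R^k$ descends to a real divisor class $c(\chi')$ on $Y_\chi$ (see \S~\ref{git}).

\begin{thm}\label{vgit}
Let $R$ be positive. Then there are a smooth projective surface $S$, a class $\alpha$, vector bundles $E_x$ $(x\in X)$ of class $\alpha$, and stability conditions $\sigma_\chi=\sigma_{(\beta(\chi),\omega)}$ with $\beta(\chi)$ affine in $\chi$, such that the following hold for $\chi,\chi'$ in a neighbourhood of $0$.

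\noindent\emph{(i)} $E_x$ is $\sigma_\chi$-semistable if and only if $x\in X_\chi$.

\noindent\emph{(ii)} If $\chi$ lies in a chamber, then $x\mapsto E_x$ induces an isomorphism of $Y_\chi$ onto a connected component of $M_S(\alpha,\sigma_\chi)$. This component consists of stable objects and has a universal family depending only on the chamber.

\noindent\emph{(iii)} For $\chi'$ in the closure of that chamber, $\ell_{\sigma_{\chi'}}$ is a positive multiple of $c(\chi')$.

Moreover, for each $k$ there is one surface $S_k$ which serves for all positive $\Z^k$-graded $R$ defined over $\Qb$.
\end{thm}

Since $X_\chi$ depends only on the ray of $\chi$, nothing is lost by working near $0$. We prove Theorem~\ref{vgit} in \S~\ref{torus}.

Craw--Smith \cite{CS} and Craw--Winn \cite{CW} realized a given toric variety or Mori dream space as a moduli space of modules. We use quivers of the same kind. What we add is a linear family of weights, obtained by differentiating a box spline, which realizes all chambers and walls at once.

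\subsection{Application to birational maps}

Consider a diagram of birational morphisms between normal projective varieties
\begin{equation}\label{zig}
Y_0\to Z_1\leftarrow Y_1\to Z_2\leftarrow\cdots\to Z_m\leftarrow Y_m .
\end{equation}
Identity maps are allowed. Every birational map between normal projective varieties gives such a diagram, through the normalization of its graph. So does every finite sequence of flips, flops, blow-ups and divisorial contractions.

\begin{mainthm}\label{main}
For every diagram \eqref{zig} there are a smooth projective surface $S$, a class $\alpha\in K(S)$ and a path $\sigma_s$ $(0\le s\le 2m)$ of geometric stability conditions on $S$ with the following properties.

\noindent\emph{(i)} There is a family $\E_i$ of vector bundles on $S$, parametrized by $Y_i$, whose members are $\sigma_s$-stable for $|s-2i|<1$. For these $s$ it identifies $Y_i$, as a scheme, with a connected component of $M_S(\alpha,\sigma_s)$.

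\noindent\emph{(ii)} The members of $\E_{i-1}$ and $\E_i$ are $\sigma_{2i-1}$-semistable. The Stein factorizations of the resulting morphisms
$$Y_{i-1}\to M_S(\alpha,\sigma_{2i-1})\leftarrow Y_i$$
are the given morphisms $Y_{i-1}\to Z_i\leftarrow Y_i$.

\noindent\emph{(iii)} The families $\E_i$ have isomorphic members at corresponding general points.

Moreover, there is one surface $S$ which serves for all diagrams defined over $\Qb$.
\end{mainthm}

The proof is given in \S~\ref{proof}. We point out what is not claimed. The moduli spaces may have further components, which we do not describe. The path may meet several walls at the same point. The surface is a complete intersection of large degree, and we say nothing about Toda's question for $D^b(Y)$ itself.

Some restriction on the field of definition is needed in the last assertion, because a fixed surface has only countably many moduli spaces of the kind in \S~\ref{geom}.

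\bigskip
\noindent\textbf{Convention}
\medskip

\noindent Schemes are of finite type over $\C$. Modules over a quiver with relations are finite dimensional representations, and $\md B$ denotes their category. We write $T_i$ for the simple module at a vertex $i$ and $P_i$ for its projective cover. A line bundle and its first Chern class are denoted by the same letter.

\section{Generalities on stability conditions}

\subsection{Geometric Bridgeland stability conditions}\label{geom}

For every real $\beta$ and ample $\omega$, the pair $\sigma_{(\beta,\omega)}$ is a Bridgeland stability condition depending continuously on $(\beta,\omega)$; see \cite[\S~6]{MS}. On a class $\alpha$ with $\ch(\alpha)=(r,c_1,\ch_2)$ its central charge is
\begin{equation}\label{charge}
Z(\alpha)=-\ch_2+c_1\cdot\beta+\frac r2(\omega^2-\beta^2)+\sqrt{-1}\,\omega\cdot(c_1-r\beta).
\end{equation}

For $r>0$ put $\mu=c_1\cdot\omega/r$ and $\nu_\beta=(\ch_2-c_1\cdot\beta)/r$. A torsion free sheaf $E$ is \emph{twisted stable} if
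$$(\mu(F),\nu_\beta(F))<(\mu(E),\nu_\beta(E))$$
in the lexicographic order for all subsheaves $0\ne F\subsetneq E$. Twisted semistability is defined with $\le$.

\begin{prop}\label{ohk}
\emph{(\cite[Theorem~3.8]{Oh})} Let $\omega$ be an integral ample divisor. Assume that $r>0$, that $c_1^2-2r\ch_2\ge0$ and that $(c_1-r\beta)\cdot\omega=1/r$. Then the $\sigma_{(\beta,\omega)}$-(semi)stable objects of the heart with Chern character $(r,c_1,\ch_2)$ are exactly the twisted (semi)stable sheaves with this Chern character.
\end{prop}

This is the case $t=1$ of the cited theorem. Its additional hypothesis $\operatorname{Re}Z(\alpha)\ge0$ holds here, since
$$2r\operatorname{Re}Z(\alpha)=(c_1^2-2r\ch_2)+r^2\omega^2-(c_1-r\beta)^2$$
and $(c_1-r\beta)^2\le 1$ by the Hodge index theorem.

In this situation $M_S(\alpha,\sigma)$ is the projective moduli space of twisted semistable sheaves, constructed for rational $\beta$ in \cite{MW}. The case of real $\beta$ reduces to the rational one. Indeed, saturated subsheaves of equal slope in $\mu$-semistable sheaves of class $\alpha$ form a bounded family. Hence (semi)stability depends only on the position of $\beta$ relative to finitely many rational hyperplanes.

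The points of $M_S(\alpha,\sigma)$ are S-equivalence classes. The stable sheaves form an open subscheme whose completed local rings pro-represent the deformation functors (cf.\ \cite[Chapter~4]{HL}).

\subsection{The Bayer--Macr\`i class}\label{bm}

Let $\E$ be a family of $\sigma$-semistable objects of class $\alpha$ over a projective scheme $Y$. For a curve $\Gamma\subset Y$ put
$$\ell_\sigma\cdot\Gamma=\operatorname{Im}\left(-\frac{Z(\mathbf Rp_{S*}(\E|_{S\times\Gamma}))}{Z(\alpha)}\right).$$
By the Positivity Lemma of \cite{BM1}, this defines a nef class on $Y$. Moreover $\ell_\sigma\cdot\Gamma=0$ if and only if two general objects parametrized by $\Gamma$ are S-equivalent.

\subsection{Modules and thick embeddings}

A module $N$ is $\theta$-stable if $\theta(N)=0$ and $\theta(N')>0$ for all submodules $0\ne N'\subsetneq N$. Semistability is defined with $\ge$.

Let $B$ be triangular. An exact $\C$-linear functor $\Psi\colon\md B\to\Coh(S)$ is given by $\Psi(B)\otimes_B(\,\cdot\,)$, so it can be applied to a family $\N=(\N_i)$ of modules. Since the quiver has no oriented cycles, $\Psi(\N)$ has a filtration with factors
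\begin{equation}\label{filt}
\Psi(T_i)\boxtimes\N_i .
\end{equation}
In particular it is flat over the base.

\begin{lem}\label{open}
Let $(\alpha,\sigma)$ be as in Proposition~\ref{ohk}. Suppose that a thick embedding $\Psi$ takes the $\theta$-stable modules of dimension vector $d$ to $\sigma$-stable sheaves of class $\alpha$. Then the induced morphism $M_B^s(d,\theta)\to M_S(\alpha,\sigma)$ is an open immersion.
\end{lem}
\begin{proof}
The morphism is injective on closed points, because $\Psi$ is fully faithful. So it suffices to identify the deformation functors of $N$ and $\Psi(N)$.

Let $\E$ be a flat deformation of $\Psi(N)$ over an Artin local $\C$-algebra $A$ of length $l$. As a sheaf on $S$, it is an iterated extension of $l$ copies of $\Psi(N)$. Hence $\E\cong\Psi(\widetilde N)$ with $\dim\widetilde N=l\dim N$.

By full faithfulness $A$ acts on $\widetilde N$, and by exactness $\widetilde N\otimes_A\C\cong N$. The dimension count shows that $\widetilde N$ is free over $A$. Thus $\E$ comes from a deformation of $N$, which is unique by full faithfulness.
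\end{proof}

\section{Modules as vector bundles on a surface}\label{sheaves}

\subsection{Line bundles of equal slope}

Apart from the conditions on the classes of the $L_i$, the next proposition is due to Orlov \cite{Or}. We go through the construction in order to obtain these conditions.

\begin{prop}\label{tower}
Let $B\neq0$ be triangular. Then there are a smooth projective variety $W$ of dimension $n\ge3$ with $H^*(\mo_W)=\C$, and a fully faithful functor $\Psi\colon D^b(B)\to D^b(W)$, with the following properties.

\noindent$(1)$ The objects $L_i=\Psi(T_i)$ are line bundles, linearly independent in $\ns(W)\otimes\R$.

\noindent$(2)$ For some real ample class $H$, the degree $L_i\cdot H^{n-1}$ is independent of $i$.
\end{prop}

By (1), $\Psi$ restricts to an exact functor from $\md B$ to vector bundles.

\begin{proof}
We use induction on the number of vertices. Let $0$ be a source of the quiver, and let $B'$ be obtained by deleting it. Let $W'$ and $\Psi'$ be given for $B'$, where $W'$ is a point if $B'=0$. The radical of $P_0$ is a $B'$-module. Let $V$ be its image under $\Psi'$.

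\medskip\noindent\textbf{Step 1.} We define a smooth projective morphism $q\colon W_1\to W'$ and a line bundle $G$ on $W_1$.
\begin{itemize}
\item If $\rk V\ge2$, let $W_1$ be the bundle of lines in $V$ and let $G=\mo(-1)$.
\item If $\rk V=1$, let $W_1=W'\times F$ and $G=V\boxtimes\mo_F(-e)$, where $F$ is the blow-up of $\PP^2$ at a point and $e$ is the exceptional curve.
\item If $V=0$, let $W_1=W'\times\PP^1\times\PP^1$ and $G=\mo(-1,1)$.
\end{itemize}
In each case $\mathbf Rq_*\mo=\mo$, $\mathbf Rq_*G=0$ and $\mathbf Rq_*G^{-1}=V^\vee$.

Put $W=W_1\times\PP^1$ and $L_0=G\boxtimes\mo(2)$, and let $p\colon W\to W'$ be the projection. Then $p^*$ is fully faithful. Functorially in $E\in D^b(W')$, we have
\begin{equation}\label{ext}
\Ext^*(p^*E,L_0)=0,\qquad \Ext^{j}(L_0,p^*E)\cong\Ext^{j-1}(V,E).
\end{equation}
The identity of $V$ therefore defines an extension
$$0\to p^*V\to\cP_0\to L_0\to0.$$
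By functoriality, its connecting maps $\Ext^{j-1}(p^*V,p^*E)\to\Ext^j(L_0,p^*E)$ are the isomorphisms in \eqref{ext}. It follows that
$$\Ext^*(\cP_0,p^*E)=0,\qquad\Ext^*(p^*E,\cP_0)=\Ext^*(E,V),\qquad\Ext^*(\cP_0,\cP_0)=\C.$$

Thus the bundles $\cP_0$ and $\cP_i=p^*\Psi'(P_i)$, $i\ne0$, have no higher Ext groups between them. Their morphisms are those of the projective modules $P_i$. Applying $P_i\mapsto\cP_i$ to bounded complexes of projective modules gives a fully faithful functor $\Psi$. It extends $p^*\Psi'$ and takes $T_0$ to $L_0$. Only $L_0$ has nonzero degree on the last factor $\PP^1$, so (1) holds.

\medskip\noindent\textbf{Step 2.} Let $n'=\dim W'$ and $n_1=\dim W_1=n'+f$. In each of the three cases there is a $q$-ample class $\xi$ such that $G\cdot\xi^{f-1}<0$ on the fibres of $q$.

For $H'$ ample on $W'$ and small $\varepsilon>0$, the class $H_1=q^*H'+\varepsilon\xi$ is ample. There are constants $c,c'>0$ such that, for every divisor $D$ on $W'$,
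\begin{align*}
q^*D\cdot H_1^{n_1-1}&=\varepsilon^{f}\bigl(c\,D\cdot H'^{\,n'-1}+O(\varepsilon)\bigr),\\
G\cdot H_1^{n_1-1}&=\varepsilon^{f-1}\bigl(-c'H'^{\,n'}+O(\varepsilon)\bigr).
\end{align*}

Suppose $B'\ne0$, and let $1$ be one of its vertices. By induction, the equations $(L_i-L_1)\cdot H'^{\,n'-1}=0$, $i\ne0,1$, have an ample solution. Their differentials there are independent, because the form $x\cdot y\cdot H'^{\,n'-2}$ is nondegenerate by the Hodge index theorem.

By the implicit function theorem, for small $\varepsilon$ we can perturb $H'$ so that all $q^*L_i\cdot H_1^{n_1-1}$ have the same value $a$. If $B'=0$, put $a=0$. For small $\varepsilon$ we have $b:=G\cdot H_1^{n_1-1}<a$.

Let $h$ be the class of a point of the last factor $\PP^1$, and put $H=H_1+sh$. Then
$$L_i\cdot H^{n_1}=n_1sa\quad(i\neq0),\qquad L_0\cdot H^{n_1}=n_1sb+2H_1^{n_1}.$$
These agree for $s=2H_1^{n_1}/(n_1(a-b))>0$. This proves (2).
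\end{proof}

\subsection{Restriction to a surface}

Choose a rational ample class $H_0$ close to $H$. The linear equations $(L_i-L_j)\cdot H_0^{n-2}\cdot\omega=0$ in $\omega$ have constant rank for $H_0$ near $H$. For $H_0=H$ they are solved by $\omega=H$. Hence they have a rational ample solution $\omega$, which we scale to be integral.

We cut $W$ successively by $n-2$ general divisors, each a sufficiently large multiple of $H_0$, and obtain a smooth surface $S$. By Serre duality and Serre vanishing, we may assume that the restriction maps
$$H^l(W,L_i^{-1}\otimes L_j)\to H^l(S,L_i^{-1}\otimes L_j|_S)$$
are bijective for $l\le1$ and injective for $l=2$. Equivalently, $H^l(W,I_S\otimes L_i^{-1}\otimes L_j)=0$ for $l\le2$.

This vanishing persists when $L_i$ and $L_j$ are replaced by iterated extensions of these line bundles. Hence $N\mapsto\Psi(N)|_S$ is a thick embedding.

From now on $\Psi$, $L_i$ and $\omega$ denote the restrictions to $S$. The $L_i$ are still linearly independent, by the Hodge index theorem. They all have the same slope $\mu_0=L_i\cdot\omega$. In particular every $\Psi(N)$ is $\mu$-semistable.

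\begin{lem}\label{sat}
Every saturated subsheaf $F\subset\Psi(N)$ of slope $\mu_0$ equals $\Psi(N')$ for a submodule $N'\subset N$.
\end{lem}
\begin{proof}
As $\Psi$ is exact and fully faithful, it is enough to show that $F$ lies in the image of $\Psi$. We use induction on $\dim N$. Put $E=\Psi(N)$, and let $L\subset E$ be the line bundle given by a simple submodule.

If $F\cap L\ne0$, then $L\subset F$ since $F$ is saturated. By induction $F/L\subset E/L$ lies in the image, and hence so does $F$.

If $F\cap L=0$, then $F$ embeds in $E/L$. Its saturation $F'$ has slope $\mu_0$ by semistability, so $F'$ lies in the image. Both $F$ and $F'$ are saturated subsheaves of vector bundles on a smooth surface, so they are locally free. They have the same rank and degree. Hence the determinant of $F\to F'$ vanishes nowhere, and $F\cong F'$.
\end{proof}

\subsection{Proof of Theorem~\ref{surf}}

Put $r=\sum d_i$ and $\alpha=\sum d_i[L_i]$. The differences $L_i-L_1$, $i\neq1$, are independent and orthogonal to $\omega$. So the intersection form is nondegenerate on the span of these classes and $\omega$. In this span there is a unique $\beta=\beta(\theta)$ such that
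$$\beta\cdot\omega=\mu_0-\frac1{r^2}\qquad\text{and}\qquad\nu_\beta(L_i)+\theta_i\ \text{ is independent of }i .$$
It is an affine function of $\theta$.

We have $(c_1(\alpha)-r\beta)\cdot\omega=1/r$. The Bogomolov inequality holds for $\alpha$, since $\bigoplus L_i^{\oplus d_i}$ is $\mu$-semistable. Hence Proposition~\ref{ohk} applies.

The twisted (semi)stability of a $\mu$-semistable sheaf can be tested on saturated subsheaves of the same slope. For $\Psi(N)$, these come from submodules $N'$ by Lemma~\ref{sat}. For such a submodule,
$$\nu_\beta(\Psi(N))-\nu_\beta(\Psi(N'))=\frac{\theta(N')}{\dim N'}.$$
This proves (i), and (ii) follows from Lemma~\ref{open}.

By \eqref{charge} we have $Z(L_i)=z+\theta_i$, where $z$ is independent of $i$ and $\operatorname{Im}z=1/r^2$. Thus $Z(\alpha)=rz$. By \eqref{filt}, for a curve $\Gamma$ in the base of $\N$, the class of $\mathbf Rp_{S*}(\Psi(\N)|_{S\times\Gamma})$ is
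$$\sum_i\deg(\N_i|_\Gamma)[L_i]+\chi(\mo_\Gamma)\,\alpha .$$
Therefore
$$\ell_\sigma=\frac{\operatorname{Im}z}{r|z|^2}\sum_i\theta_i\,c_1(\N_i),$$
which is (iii).\qed

\section{Torus quotients as moduli of modules}\label{torus}

\subsection{Wall-and-chamber structure}\label{git}

Let $R$ be positive and $X=\Spec R$. We recall some facts from \cite{Th}, \cite{HK}, \cite{BH}.

For $x\in X$, let $C_x\subset\R^k$ be the cone spanned by the degrees of the homogeneous elements which do not vanish at $x$. Then $X_\chi=\{x\mid\chi\in C_x\}$. For $\chi\in\Z^k$ the quotient is $Y_\chi=\Proj\bigoplus_{l\ge0}R_{l\chi}$.

The set of $\chi$ with $X_\chi\ne\emptyset$ is the support of a finite rational fan. Two points of the support have the same $X_\chi$ exactly when they lie in the relative interior of the same cone. A \emph{chamber} is the interior of a $k$-dimensional cone $C$ of this fan. For $\chi$ in this chamber we have $X_\chi=\{x\mid C\subset C_x\}$, and we write $X_C$ and $Y_C$ for $X_\chi$ and $Y_\chi$.

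For rational $\chi'\in C$ there is a natural morphism $Y_C\to Y_{\chi'}$, and $c(\chi')$ is the pull back of an ample class under it.

For each $C$ choose a finite set $\Sigma_C\subset\Z^k\setminus\{0\}$ which spans the cone $C$ and contains a basis of $\Z^k$. There is an integer $l>0$ such that $R_{la}$ has no common zero on $X_C$, for all $C$ and all $a\in\Sigma_C$. Replacing $R$ by $\bigoplus_uR_{lu}$ changes neither the cones $C_x$ nor the quotients, and it only rescales $c$. So we assume $l=1$.

Choose a finite set $\G$ of homogeneous generators of $R$, of nonzero degrees, which contains a basis of $R_a$ for every $a\in\bigcup_C\Sigma_C$. Let $\Sigma$ be the set of their degrees.

Fix a basis $a_1,\dots,a_k$ of $\Z^k$ in each $\Sigma_C$. The open sets $\{g_1\cdots g_k\ne0\}$, with $g_i\in\G$ of degree $a_i$, cover $X_C$. They are contained in $X_C$, since the cone spanned by the $a_i$ meets the chamber. Hence $X_C\to Y_C$ is a principal $(\C^*)^k$-bundle, and $Y_C$ is covered by the charts
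\begin{equation}\label{chart}
\Spec R/(g_1-1,\dots,g_k-1).
\end{equation}
Each $u\in\Z^k$ gives a line bundle $\mo(u)$ on $Y_C$ of class $c(u)$, and the elements of $R_u$ give sections of it.

\subsection{The quiver}

Let $e_1,\dots,e_k$ be the standard basis of $\Z^k$. Consider the Minkowski sum of segments
$$\Pi=\sum_{i=1}^k[0,e_i]+\sum_{a\in\Sigma}[0,a].$$
Let $\delta(u)$ be the Euclidean distance from $u$ to $\Pi$. For a large number $\rho$ put
$$\Omega=\{u\in\Z^k\mid\delta(u)<\rho\}.$$

We form the quiver with vertex set $\Omega$ and with an arrow $f\colon u\to u+\deg f$ for each $f\in\G$, whenever both ends lie in $\Omega$. It has no oriented cycles, as $R$ is positive. We impose two kinds of relations.
\begin{itemize}
\item $fg=gf$ at every vertex from which both paths exist.
\item A finite set of homogeneous defining relations of $R$ as a quotient of $\C[\G]$, with the monomials read as paths starting at $0$. These paths exist when $\rho$ is large.
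\end{itemize}
Let $B$ be the resulting triangular algebra. If $R$ is defined over $\Qb$, we make all choices over $\Qb$.

For $x\in X$, let $N_x$ be the module which has $\C$ at each vertex and in which $f$ acts by $f(x)$. Over $Y_C$ these modules form a family with $\N_u=\mo(u)$.

\begin{lem}\label{rigid}
If $\rho$ is large, the following hold for each of the chosen bases $a_1,\dots,a_k$.

\noindent$(1)$ The graph on $\Omega$ with edges $\{u,u+a_i\}$ is connected.

\noindent$(2)$ Let $N$ be a representation of $B$ by free modules of rank one over a commutative $\C$-algebra $A$. Suppose that elements $g_i\in\G$ of degree $a_i$ act invertibly on all their arrows. Then there are a homomorphism $x\colon R\to A$ with $x(g_i)=1$ and bases of the $N_u$ in which every arrow $f$ acts by $x(f)$. The bases are unique up to a common unit, and $x$ is unique.
\end{lem}
\begin{proof}
Let $D$ be the largest length of a vector in $\Sigma$. As $|u|\to\infty$, the gradient of $\delta$ on the ball of radius $2D$ around $u$ becomes uniformly close to $u/|u|$. Hence there is $r_0$ with the following property.
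\begin{quote}
$(*)$ If $\delta(u)\ge r_0$, then some $e\in\{\pm a_1,\dots,\pm a_k\}$ satisfies $\delta(u'+e)<\delta(u')$ for all $u'$ with $|u'-u|\le D$.
\end{quote}
Choose a box $\Omega_0=\{\sum n_ia_i\mid n_i\in\Z,\ |n_i|\le n_0\}$ containing $\Sigma$ and all lattice points with $\delta<r_0$. Neither $r_0$ nor $\Omega_0$ depends on $\rho$, so we may assume $\Omega_0\subset\Omega$. By $(*)$ every vertex is joined to $\Omega_0$. This proves (1), and also the uniqueness in (2).

On the box $\Omega_0$ the arrows $g_i$ commute and are invertible. So there are bases in which they all act by $1$. For $f\in\G$ of degree $a$, the set $\Omega_0\cap(\Omega_0-a)$ is again a nonempty box. The relations $fg_i=g_if$ then show that all arrows $f$ inside $\Omega_0$ act by one element $x(f)$.

We keep these bases at the vertices with $\delta<r_0$. We treat the remaining vertices one at a time, in order of increasing $\delta$. Suppose that every arrow $f$ between treated vertices acts by $x(f)$, and let $u$ be the next vertex. Take $e=\pm a_i$ as in $(*)$. Then $u+e$ has been treated. We choose the basis at $u$ so that the arrow $g_i$ between $u$ and $u+e$ acts by $1$.

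Let $f$ be an arrow, in either direction, between $u$ and a treated vertex $u'$. By $(*)$, the vertex $u'+e$ has been treated as well. Consider the relation $fg_i=g_if$ on the possibly degenerate parallelogram with vertices $u,u',u+e,u'+e$. Both arrows $g_i$ in it act by $1$, and the arrow $f$ between $u+e$ and $u'+e$ acts by $x(f)$. Hence the given arrow also acts by $x(f)$.

This completes the induction. The relations of the second kind show that $x$ is a homomorphism on $R$.
\end{proof}

\subsection{The weights}

We regard a weight as a function on $\Omega$, and write $\mathbf 1_u$ for the indicator function of a vertex $u$.

\begin{lem}\label{spline}
There are a linear map $\R^k\to\R^\Omega$, $\chi\mapsto\theta_\chi$, defined over $\Q$, and numbers $w_a(u)>0$ for $a\in\Sigma$ and $u\in\Omega\cap(\Omega-a)$, such that
\begin{equation}\label{flow}
\theta_a=\sum_uw_a(u)(\mathbf 1_{u+a}-\mathbf 1_u),\qquad\sum_uw_a(u)=1\qquad(a\in\Sigma).
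\end{equation}
\end{lem}
\begin{proof}
The conditions form a finite system of rational linear equations and strict inequalities. So it is enough to find a real solution. We use the differentiation rule for box splines (cf.\ \cite{BHR}).

For $a\in\Z^k$ put $(I_ah)(y)=\int_0^1h(y-ta)\,dt$. These operators commute, and
$$\partial_a(I_ah)(y)=h(y)-h(y-a).$$
Let $\varphi\ge0$ be a smooth function of integral $1$ which is positive exactly on the open ball of radius $\rho$ around $0$. Put
$$\psi=I_{e_1}\cdots I_{e_k}\prod_{b\in\Sigma}I_b\,\varphi,\qquad
\psi_a=I_{e_1}\cdots I_{e_k}\prod_{b\in\Sigma\setminus\{a\}}I_b\,\varphi .$$

Let $K$ and $K_a$ be the open convex sets on which $\psi$ and $\psi_a$ are positive. Then $K=\{\delta<\rho\}$ and $K=K_a+[0,a]$. Looking at each line parallel to $a$, we find $K_a=K\cap(K-a)$. Thus, for a lattice point $u$, we have $\psi_a(u)>0$ exactly when $u$ and $u+a$ both lie in $\Omega$.

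Define $\theta_\chi(u)=-\partial_\chi\psi(u)$ and $w_a(u)=\psi_a(u)$. Then $\theta_a(u)=\psi_a(u-a)-\psi_a(u)$, which is the first equation in \eqref{flow}. The second follows from
$$\sum_{u\in\Z^k}(I_{e_1}\cdots I_{e_k}h)(u)=\int_{\R^k}h .\qedhere$$
\end{proof}

Since $\Sigma$ spans $\R^k$, equation \eqref{flow} implies that for all $\chi$
\begin{equation}\label{moment}
\sum_u\theta_\chi(u)=0,\qquad\sum_u\theta_\chi(u)\,u=\chi .
\end{equation}

\begin{prop}\label{king}
$(1)$ The module $N_x$ is $\theta_\chi$-semistable if and only if $x\in X_\chi$.

\noindent$(2)$ Let $\chi$ lie in the chamber with closure $C$. Then $N_x$ is $\theta_\chi$-stable for $x\in X_C$, and the resulting morphism $Y_C\to M^s_B((1,\dots,1),\theta_\chi)$ is an open immersion.
\end{prop}
\begin{proof}
(1) Let $\Sigma_x$ be the set of degrees of the $f\in\G$ with $f(x)\ne0$. It spans the cone $C_x$. Submodules of $N_x$ correspond to subsets $\Omega'\subset\Omega$ which are closed under the arrows $u\to u+a$ with $a\in\Sigma_x$. For such $\Omega'$ and $a$, equation \eqref{flow} gives
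\begin{equation}\label{cut}
\theta_a(\Omega')=\sum_{u\in\Omega\setminus\Omega',\ u+a\in\Omega'}w_a(u)\ \ge\ 0 .
\end{equation}
By linearity, $N_x$ is semistable when $\chi\in C_x$.

If $\chi\notin C_x$, choose a linear form $\lambda$ which is nonnegative on $C_x$ and negative at $\chi$. The sets $\Omega_t=\{u\in\Omega\mid\lambda(u)\ge t\}$ define submodules. By \eqref{moment},
$$\int_\R\theta_\chi(\Omega_t)\,dt=\lambda(\chi)<0.$$
So one of these submodules destabilizes $N_x$.

(2) We have $\Sigma_C\subset\Sigma_x$, and $\chi$ is a combination of the elements of $\Sigma_C$ with all coefficients positive. If $\theta_\chi(\Omega')=0$, then \eqref{cut} shows that no edge $\{u,u+a_i\}$ joins $\Omega'$ to its complement. By Lemma~\ref{rigid}~(1), $\Omega'$ is empty or equal to $\Omega$. Hence $N_x$ is stable.

The moduli space is fine, since the dimension vector is indivisible \cite{K}. Consider its open subscheme on which all arrows $g_1,\dots,g_k$ are invertible. The preimage of this subscheme in $Y_C$ is the chart \eqref{chart}. By Lemma~\ref{rigid}~(2), the chart maps isomorphically onto it.
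\end{proof}

\subsection{A universal algebra}

The next proposition is needed only for the assertions over $\Qb$. As in proofs of Mn\"ev's theorem (cf.\ \cite{V}), we break equations into single additions and multiplications. We then record the list of these operations in rigid data inside the module.

\begin{prop}\label{univ}
For each $k$ there is a triangular algebra $B_k$, with integral weights $\eta,\eta_1,\dots,\eta_k$, which has the following property. Let $B$ be a triangular algebra defined over $\Qb$, with integral weights $\vartheta_1,\dots,\vartheta_k$. Then there is a thick embedding $F\colon\md B\to\md B_k$ such that for every $N$:

\noindent$(1)$ $\eta(F(N))=0$ and $\eta_j(F(N))=\vartheta_j(N)$;

\noindent$(2)$ every submodule $M\subset F(N)$ either satisfies $\eta(M)\ge1$ or equals $F(N')$ for a submodule $N'\subset N$.
\end{prop}
\begin{proof}
\textbf{Step 1.} Let $A_k$ be the algebra generated by three commuting $\mathfrak{sl}_2$-triples with Cartan elements $h_1,h_2,h_3$, by elements $X_1,X_2,X_3$, and by idempotents $\pi_=,\pi_+,\pi_\times,\pi_\circ,\pi_1,\dots,\pi_{2k}$, subject to the following relations.
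\begin{itemize}
\item $X_j$ commutes with $h_j$ and with the other two triples.
\item Each of the idempotents commutes with $h_1,h_2,h_3$.
\item $\pi_=(X_1-X_2)=\pi_=(X_1-X_3)=0$.
\item $\pi_+(X_1+X_2-X_3)=\pi_\times(X_1X_2-X_3)=\pi_\circ(X_1-1)=0$.
\item The elements $\epsilon_s=\pi_sX_1$, $1\le s\le2k$, are orthogonal idempotents.
\end{itemize}
This algebra is finitely presented and depends only on $k$.

Let $B_0$ be a form of $B$ over a number field, regarded as a finite dimensional $\Q$-algebra. Then $B$ is a direct factor of $B_0\otimes_\Q\C$.

We clear denominators in a finite presentation of $B_0$ and give names to all partial sums and products. This presents $B_0$ by generators $x_1,\dots,x_n$ and a list of relations of the forms
$$x_i+x_j=x_l,\qquad x_ix_j=x_l,\qquad x_i=1 .$$
By adding redundant generators, we may assume that the vertex idempotents are among the $x_i$ and that $n$ is as large as we like. Write $\vartheta_j=\kappa_{2j-1}-\kappa_{2j}$, where the $\kappa_s$ are weights with nonnegative integral entries.

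Let $U$ be the irreducible $\mathfrak{sl}_2$-module of dimension $n$, with weight basis $v_1,\dots,v_n$. For a module $N$ over $B_0\otimes\C$, we make $N\otimes U^{\otimes3}$ into an $A_k$-module. The three triples act on the three factors $U$. On the weight space $N\otimes v_i\otimes v_j\otimes v_l$, the elements $X_1,X_2,X_3$ act by $x_i,x_j,x_l$. Each idempotent acts by $1$ on the following triples $(i,j,l)$, and by $0$ on the others.
\begin{itemize}
\item For $\pi_=$, take the triples with $i=j=l$.
\item For $\pi_+,\pi_\times,\pi_\circ$, take the triples for which the corresponding relation is in the list.
\item For $\pi_s$, take for each vertex $u$ exactly $\kappa_s(u)$ triples in which $x_i$ is the idempotent of $u$. As $n$ is large, these sets can be chosen disjoint for different $s$.
\end{itemize}
All relations of $A_k$ hold. For a $B$-module $N$, the rank of $\epsilon_s$ is $\kappa_s(N)$.

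By Schur's lemma and the action of $X_1$, every homomorphism between such modules comes from a homomorphism between the modules $N$. For the same reason, every submodule has the form $N'\otimes U^{\otimes 3}$ with $N'$ a submodule of $N$.

Now consider an extension of two such modules. By complete reducibility, it has the form $N\otimes U^{\otimes3}$ over $\mathfrak{sl}_2^3$. An idempotent which acts by $0$ (or by $1$) on both the subspace and the quotient of a weight space acts in the same way on the whole weight space. So the idempotents act as above.

The first relation shows that the action of $X_j$ on a weight space depends only on the $j$-th index. The relations for $\pi_=$ show that $X_1,X_2,X_3$ give the same operators $x_1,\dots,x_n$ on $N$. The relations for $\pi_+,\pi_\times,\pi_\circ$ show that these operators satisfy the list. Hence $N\mapsto N\otimes U^{\otimes3}$ is a thick embedding, and so is its restriction to $\md B$.

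\medskip\noindent\textbf{Step 2.} Present $A_k$ by a finite quiver with vertices $\epsilon_0=1-\sum_{s\ge1}\epsilon_s$ and $\epsilon_1,\dots,\epsilon_{2k}$, and with finitely many relations. After adding arrows, we may assume that the relations involve only paths of length at most two.

Let $B_k$ have vertices $(s,l)$ for $0\le s\le2k$ and $l=0,1,2$. For $l=0,1$ it has arrows $t\colon(s,l)\to(s,l+1)$, and an arrow $y\colon(s,l)\to(s',l+1)$ for each arrow $y\colon s\to s'$ of $A_k$. Its relations are $ty=yt$, together with the relations of $A_k$ padded by $t$ to length two.

An $A_k$-module gives a $B_k$-module by taking three copies of it, with $t$ acting as the identity. This identifies $\md A_k$ with the category of $B_k$-modules on which all arrows $t$ are invertible. That category is closed under extensions. Let $F$ be the composite of the two embeddings, and put
$$\eta(M)=\sum_s\bigl(\dim M_{(s,2)}-\dim M_{(s,0)}\bigr),\qquad
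\eta_j(M)=\dim M_{(2j-1,0)}-\dim M_{(2j,0)}.$$
Then (1) holds. On a submodule $M\subset F(N)$ the arrows $t$ are injective. So $\eta(M)\ge0$, with equality only if they are invertible. This gives (2).
\end{proof}

\subsection{Proof of Theorem~\ref{vgit}}

Apply Theorem~\ref{surf} to the algebra $B$ above with $d=(1,\dots,1)$. Put $E_x=\Psi(N_x)$ and $\beta(\chi)=\beta(\theta_\chi)$. Then (i) follows from Proposition~\ref{king}~(1).

By Proposition~\ref{king}~(2) and Theorem~\ref{surf}~(ii), the morphism $Y_C\to M_S(\alpha,\sigma_\chi)$ is an open immersion. As $Y_C$ is projective and irreducible, its image is a connected component. This proves (ii).

By Theorem~\ref{surf}~(iii) and \eqref{moment}, the class $\ell_{\sigma_{\chi'}}$ is a positive multiple of
$$\sum_u\theta_{\chi'}(u)\,c(u)=c(\chi').$$
This proves (iii).

Let $S_k$ and $\Psi_k$ be given by Theorem~\ref{surf} for $B_k$. Suppose that $R$ is defined over $\Qb$. We rescale the map $\chi\mapsto\theta_\chi$ so that the weights $\vartheta_j=\theta_{e_j}$ are integral. We take $F$ from Proposition~\ref{univ} and put
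$$\eta_\chi=\eta+\sum_j\chi_j\eta_j .$$

For $\chi$ near $0$, we have $|\sum_j\chi_j\eta_j|<1$ on all dimension vectors bounded by that of $F(N_x)$. By Proposition~\ref{univ}, a module $N$ of dimension vector $(1,\dots,1)$ is then $\theta_\chi$-(semi)stable if and only if $F(N)$ is $\eta_\chi$-(semi)stable.

Put $E_x=\Psi_kF(N_x)$ and $\beta(\chi)=\beta(\eta_\chi)$. Then (i) holds. Lemma~\ref{open}, applied to $\Psi_kF$, gives (ii) as before.

In the family $F(\N)$ the bundles at $(s,0)$ and $(s,2)$ are equal. For $s\ge1$ they are $\bigoplus_u\mo(u)^{\oplus\kappa_s(u)}$. Thus $\eta$ contributes nothing in Theorem~\ref{surf}~(iii), and we again obtain a positive multiple of $c(\chi')$.\qed

\section{Proof of Main Theorem~\ref{main}}\label{proof}

We realize the diagram \eqref{zig} as a variation of quotients by a torus whose rank does not depend on $m$.

\begin{prop}\label{five}
For every diagram \eqref{zig} there is a positive $\Z^5$-graded algebra $R$, together with rational vectors $\chi_0,\dots,\chi_{2m}$, such that the following hold.

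\noindent$(1)$ Each $\chi_{2i}$ lies in a chamber whose closure contains the neighbouring vectors $\chi_{2i\pm1}$.

\noindent$(2)$ The diagram $Y_{\chi_0}\to Y_{\chi_1}\leftarrow Y_{\chi_2}\to\cdots$ is isomorphic to \eqref{zig}.

\noindent If the diagram is defined over $\Qb$, so is $R$.
\end{prop}
\begin{proof}
Rename the varieties in \eqref{zig} as $V_0,\dots,V_{2m}$. Below, $s$ is any index between $0$ and $2m$, while $t$ and $t'$ are even indices. Choose a normal projective variety $\widehat V$ with compatible birational morphisms to all $V_s$, and let $K$ be its function field. We compare $\Q$-Cartier divisors by pulling them back to $\widehat V$. By normality, pulling back does not change their spaces of sections in $K$.

\medskip\noindent\textbf{Step 1.} Choose an ample Cartier divisor $D_s$ on each $V_s$. Put $p_s=(1,s,s^2,s^3,s^4)\in\Z^5$. Let $q_t$ be the linear form on $\Z^5$ such that, identically in $s$,
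$$q_t(p_s)=(s-t)^2\bigl((s-t)^2-1\bigr).$$
It vanishes on $p_s$ for $|s-t|\le1$, and is at least $12$ on the other $p_s$.

The vectors $p_s$ with $|s-t|\le1$ are independent. So there is a linear map $\lambda^0_t$ from $\Q^5$ to the $\Q$-Cartier divisors on $V_t$ with $\lambda_t^0(p_s)=D_s$ for these $s$.

Choose an effective divisor $J$ on $\widehat V$ such that $\lambda_t^0(u)-\lambda_{t'}^0(u)\le J$ for all $t,t'$ and all $u$ within distance $1$ of some $p_s$. On each $V_t$ choose an effective Cartier divisor $J_t\ge J$. For this, take a nonzero section of a large ample twist of the direct image of $\mo(-J)$. Put
$$\lambda_t(u)=\lambda_t^0(u)+q_t(u)J_t .$$

Let $C_t$ be the cone spanned by the $p_s$ with $|s-t|=1$ and by five independent rational vectors $u$ satisfying $q_t(u)\le0$. We take these vectors $u$ so close to $p_t$ that they are within distance $1$ of it, that their first coordinate is positive, that $\lambda_t(u)$ is ample, and that $q_{t'}(u)\ge1$ for all $t'\ne t$. Then $\lambda_t$ is semiample on the rational points of $C_t$, and ample on those in its interior.

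We claim that
\begin{equation}\label{dom}
\lambda_t(u)\le\lambda_{t'}(u)\qquad\text{for all rational }u\in C_t\text{ and all }t' .
\end{equation}
It is enough to check this for $t'\ne t$ and for $u$ a generator of $C_t$. If $u=p_s$ with $|s-t|=|s-t'|=1$, both sides equal $D_s$. In every other case $q_t(u)\le0$ and $q_{t'}(u)\ge1$, so
$$\lambda_{t'}(u)-\lambda_t(u)\ge-J+J_{t'}\ge0.$$

We multiply all $\lambda_t$ and $D_s$ by one positive integer, so that each $\lambda_t$ takes $\Z^5$ to Cartier divisors.

\medskip\noindent\textbf{Step 2.} The spaces $R'_u=\bigcap_tH^0(V_t,\lambda_t(u))\subset K$ form a $\Z^5$-graded domain. By \eqref{dom}, we have $R'_u=H^0(V_t,\lambda_t(u))$ for $u\in C_t$. The sum of these spaces over $u\in C_t\cap\Z^5$ is a finitely generated algebra, by Zariski's theorem on semiample divisors (cf.\ \cite[Lemma~2.8]{HK}).

Let $R\subset R'$ be the subalgebra generated by these algebras for all $t$. It is positive, because the first coordinate is positive on each $C_t\setminus\{0\}$. It still satisfies
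\begin{equation}\label{sections}
R_u=H^0(V_t,\lambda_t(u))\qquad(u\in C_t\cap\Z^5).
\end{equation}

Let $u,u'$ be lattice points in the interior of $C_t$. Take $l>0$ such that $\lambda_t(lu)$ is base point free. For $l'\gg0$ the vector $l'u'-lu$ lies in $C_t$, and the multiplication
$$R_{lu}\otimes R_{l'u'-lu}\to R_{l'u'}$$
is surjective by Serre vanishing. Hence $X_{u'}\subset X_u$, and by symmetry the two sets are equal. Thus the interior of $C_t$ is contained in a chamber.

Let $\chi_t$ be a lattice point in the interior of $C_t$, and put $\chi_s=p_s$ for odd $s$. Then (1) holds. By \eqref{sections} and normality, $Y_{\chi_s}=\Proj\bigoplus_lR_{l\chi_s}$ is isomorphic to $V_s$ for every $s$. These isomorphisms are compatible with the identifications of the function fields with $K$, which gives (2).

If the diagram is defined over $\Qb$, all the choices can be made over $\Qb$.
\end{proof}

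We now apply Theorem~\ref{vgit} to this algebra $R$. Multiply the $\chi_s$ by a small positive number, and interpolate linearly to obtain a path $\chi_s$, $s\in[0,2m]$. Put $\sigma_s=\sigma_{\chi_s}$.

For $|s-2i|<1$, the vector $\chi_s$ lies in the chamber of $\chi_{2i}$. So (i) of the Main Theorem follows from Theorem~\ref{vgit}~(ii). A general point $x\in X$ lies in all $X_{\chi_s}$, and at its image in $Y_i$ the member of $\E_i$ is $E_x$. This proves (iii).

The members of $\E_{i-1}$ and $\E_i$ are $\sigma_{2i-1}$-semistable by Theorem~\ref{vgit}~(i). By Theorem~\ref{vgit}~(iii), the class $\ell_{\sigma_{2i-1}}$ on $Y_i$ is a positive multiple of the pull back of an ample class on $Z_i$. By \S~\ref{bm}, the morphisms $Y_i\to M_S(\alpha,\sigma_{2i-1})$ and $Y_i\to Z_i$ therefore contract the same curves. The latter has connected fibres and a normal target, so it is the Stein factorization of the former. The same argument applies to $Y_{i-1}$, and (ii) follows.

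For diagrams defined over $\Qb$ we can take $S=S_5$.\qed

\section{Wall-crossing and the minimal model program}\label{mmp}

\begin{cor}
Let $Y_0\dashrightarrow Y_1\dashrightarrow\cdots\dashrightarrow Y_m$ be a finite sequence of divisorial contractions and flips of normal projective varieties of any dimension.

\noindent$(1)$ The sequence is realized by Bridgeland wall-crossing for one class on a smooth projective surface, in the sense of Main Theorem~\ref{main}.

\noindent$(2)$ Suppose it ends with a Mori fibre space $Y_m\to Z$. Then the path can be chosen with one further wall, at which $Y_m\to Z$ is the Stein factorization of the wall-crossing morphism. Just beyond this wall all members of $\E_m$ are unstable.

\noindent If the data are defined over $\Qb$, the surface can be taken to be $S_5$.
\end{cor}
\begin{proof}
(1) For a flip, let $Z_i$ be its base. For a divisorial contraction, let $Z_i=Y_i$. This gives a diagram \eqref{zig}.

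(2) In the proof of Proposition~\ref{five}, add $V_{2m+1}=Z$ together with the pull back of an ample divisor $D_{2m+1}$ on $Z$. The direct image of $\mo_{Y_m}$ is $\mo_Z$, so the same argument identifies $Y_{\chi_{2m}}\to Y_{\chi_{2m+1}}$ with $Y_m\to Z$.

For rational $\varepsilon>0$ put $\chi=(1+\varepsilon)\chi_{2m+1}-\varepsilon\chi_{2m}$. Then $\lambda_{2m}(\chi)$ is anti-ample on the fibres of $Y_m\to Z$, so none of its multiples has a section. Hence $X_\chi=\emptyset$, and Theorem~\ref{vgit}~(i) applies.
\end{proof}

Theorem~\ref{vgit} also realizes whole chamber decompositions.

\begin{cor}
Let $Y$ be a Mori dream space. Then there are a smooth projective surface $S$, a class $\alpha$ and geometric stability conditions $\sigma_D$, for $D$ near $0$ in $N^1(Y)_\R$, with the following property. If $D$ lies in the interior of a Mori chamber, then the ample model of $D$ is a connected component of $M_S(\alpha,\sigma_D)$.
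\end{cor}
\begin{proof}
Let $R$ be the Cox ring of $Y$, formed with line bundles which give a basis of $N^1(Y)_\Q$. It is positive. By \cite[Theorem~2.3 and Proposition~2.9]{HK}, its chambers are the interiors of the Mori chambers, and its quotients are the ample models. Now apply Theorem~\ref{vgit}.
\end{proof}

\end{document}
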